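\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\begin{document}

\title{{\bf Linear codes beyond the Gilbert--Varshamov bound over large prime fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The asymptotic Gilbert--Varshamov bound is shown to be exceeded by linear codes over $\mathbb{F}_p$, for every prime $p>2^{1341}$. Together with the known results for non-prime fields, this shows that linear codes exceed the bound over all but finitely many finite fields. The result is deduced from the estimate $A(p)\ge (4/e-o(1))\log_2 p$ for Ihara's constant. The codes require a coefficient of $\log_2p$ greater than $1$, while the standard explicit form of Serre's bound has the coefficient $1/96$. The curves come from towers with pro-$2$ Galois group, in which the split points are chosen so that their Frobenius elements agree to high order in the Zassenhaus filtration. Versions for every large block length and every large genus are also proved.
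\end{abstract}

\section{Introduction.}

A linear code of length $m$ over $\mathbb{F}_q$ is a subspace $C\subseteq\mathbb{F}_q^m$. Its rate is $\dim(C)/m$, and its relative distance is $d/m$, where $d$ is the least number of nonzero coordinates in a nonzero word of $C$. Let $\alpha_q^{\rm lin}(\delta)$ be the upper limit, as $m\to\infty$, of the largest rate of a linear code of length $m$ and relative distance at least $\delta$. The Gilbert--Varshamov bound is the inequality
\begin{equation}
\alpha_q^{\rm lin}(\delta)\ge 1-H_q(\delta),\qquad 0<\delta<1-\frac1q,
\label{eq:gv}
\end{equation}
where
$$H_q(\delta)=\delta\log_q(q-1)-\delta\log_q\delta-(1-\delta)\log_q(1-\delta).$$
The right side of (\ref{eq:gv}) is the rate achieved by a random linear code. It is an old problem to decide for which $q$ one can do better. \medskip

Tsfasman, Vl\u{a}du\c{t} and Zink \cite{tvz} found the first such $q$, by applying Goppa's construction to modular and Shimura curves. Their method works for all squares $q\ge49$. Niederreiter and Xing treated many other non-prime values (see \cite{nx}), and Bassa, Beelen, Garcia and Stichtenoth \cite{bbgs1}, \cite{bbgs2} showed that (\ref{eq:gv}) can be improved for every non-prime $q\ge 49$, with the possible exception of $125$. These constructions depend on the presence of a proper subfield of $\mathbb{F}_q$. A change of alphabet carries such codes over to alphabets of prime size, but does not preserve linearity. To my knowledge, no prime field was known over which {\it linear} codes exceed the bound. I will show that every sufficiently large prime field has this property. \bigskip

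\noindent {\bf Theorem 1.1.} {\it Let $p>2^{1341}$ be a prime. Then
$$\alpha_p^{\rm lin}(\delta)>1-H_p(\delta)$$
for all $\delta$ in an open interval containing $\frac{p-1}{2p-1}$. If $p$ is sufficiently large, this inequality holds for all $\delta\in[0.18,\,0.82]$.} \bigskip

By the results just quoted, there remain only finitely many $q$ for which (\ref{eq:gv}) can be an equality for all $\delta$. \medskip

Theorem 1.1 is a consequence of a theorem on curves. Curves are understood to be smooth, projective and geometrically irreducible. Let $N_q(g)$ be the largest number of rational points on a curve of genus $g$ over $\mathbb{F}_q$, and let
$$A(q)=\limsup_{g\to\infty}\frac{N_q(g)}{g}$$
be Ihara's constant \cite{ih}. Drinfeld and Vl\u{a}du\c{t} \cite{dv} proved that $A(q)\le\sqrt q-1$, and equality holds when $q$ is a square. For large primes the known lower bound is Serre's $A(p)\ge c\log_2p$, obtained from class field towers (\cite{se1}, \cite{se2}); the value $c=1/96$ is worked out in \cite[Ch. 5]{nx}. The size of $c$ is decisive for codes, since the argument of \cite{tvz} improves on (\ref{eq:gv}) exactly when
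\begin{equation}
A(q)>\frac{\log_2 q}{\log_2(2-1/q)}=\log_2q+o(1).
\label{eq:thr}
\end{equation}

\noindent {\bf Theorem 1.2.} {\it As $q\to\infty$ through odd prime powers, and in particular through primes,
$$\liminf\frac{A(q)}{\log_2q}\ge\frac4e=1.4715\ldots.$$
Moreover, $A(q)>\log_2q+6$ for every odd $q>2^{1341}$.} \bigskip

The same construction gives curves of all large sizes. \bigskip

\noindent {\bf Theorem 1.3.} {\it Let $\varepsilon>0$, and let $q$ be an odd prime power which is sufficiently large in terms of $\varepsilon$.

\noindent (a) For every sufficiently large $m$ and every $d$ with $1\le d\le m$, there is a linear code over $\mathbb{F}_q$ of length $m$, minimum distance at least $d$, and dimension at least
$$m-d-\left(\frac e4+\varepsilon\right)\frac{m}{\log_2q}.$$
(b) For every sufficiently large $g$,}
$$N_q(g)\ge\left(\frac{4}{e+2}-\varepsilon\right)g\log_2q.$$

Part (b), with an unspecified positive constant, is due to Elkies, Howe, Kresch, Poonen, Wetherell and Zieve \cite{ehk}. \medskip

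As in Serre's proof, the towers are shown to be infinite by the theorem of Golod and Shafarevich. Two refinements of this method are taken from earlier work. The first is to apply the theorem to a Galois group in which bounded ramification is allowed, as is done by Hajir and Maire \cite{hm} for number fields, and by Kuhnt \cite{ku} and Duursma and Mak \cite{dm} for function fields. The second is to split a place by killing a Frobenius element which lies deep in the Zassenhaus filtration, and so contributes little to the Golod--Shafarevich inequality. This idea appears in the paper of Hajir, Maire and Ramakrishna \cite{hmr}. \medskip

What is added here is a way of finding many deep relations among the places of degree one, and a count of their cost. Suppose the group has $n$ generators. By the box principle, about $2^{-n^k/k}q$ rational points have Frobenius elements which agree with one another modulo the $(k+1)$-st term of the filtration. Once one of these points is split, each of the others requires only a relation of depth $k+1$. The resulting coefficient of $\log_2q$ is
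$$4\left(\frac{k}{k+1}\right)^{k+1}=1,\ \frac{32}{27},\ \frac{81}{64},\ \dots\qquad(k=1,2,3,\dots).$$
Thus quadratic relations arrive at the threshold (\ref{eq:thr}) to first order, and cubic relations pass it. \medskip

The group is described in Section 2, and Theorem 1.2 is proved in Sections 3 and 4. Section 5 contains the proof of Theorem 1.1, and Section 6 that of Theorem 1.3. The method does not reach small primes, and it does not decide whether $A(p)/\log p$ is bounded. No claim is made that the codes can be constructed efficiently.

\section{Frobenius elements and relations.}

We begin with the facts about pro-$2$ groups which will be needed. Let $F$ be the free pro-$2$ group on $\xi_1,\dots,\xi_n$, and let $I$ be the augmentation ideal of $\mathbb{F}_2[[F]]$. The Zassenhaus filtration of $F$ is given by
$$F_j=\{\xi\in F:\ \xi-1\in I^j\},\qquad j\ge1.$$
Equivalently, $F_j$ is the closed subgroup generated by the $2^a$-th powers of elements in the $i$-th term of the lower central series, for all $i,a$ with $2^ai\ge j$. Hence the image of $F_j$ in any quotient of $F$ is a characteristic subgroup of that quotient. We have $[F_i,F_j]\subseteq F_{i+j}$, and $F_j/F_{j+1}$ is a vector space over $\mathbb{F}_2$, whose dimension we denote by $c_j$. \medskip

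The sum of the spaces $F_j/F_{j+1}$ is the free restricted Lie algebra on $n$ generators, so that
$$c_j=\sum_{2^a\mid j}w_{j/2^a},\qquad w_i=\frac1i\sum_{l\mid i}\mu(i/l)n^l.$$
(See \cite{la}, \cite{mrt}.) In particular, $c_1=n$ and $c_2=n(n+1)/2$. A basis of $F_2/F_3$ is formed by the squares $\xi_i^2$ and the commutators $[\xi_i,\xi_l]$ with $i<l$. Furthermore, for fixed $k\ge1$,
\begin{equation}
[F:F_{k+1}]=2^{B_k(n)},\qquad B_k(n)=c_1+\cdots+c_k=\frac{n^k}{k}+O_k(n^{k-1}).
\label{eq:B}
\end{equation}

We will use the Golod--Shafarevich theorem in the form which takes the depths of the relations into account. (See \cite[Ch. 7]{ko} and \cite{er}.) \bigskip

\noindent {\bf Theorem 2.1.} {\it Let $G$ be the quotient of $F$ by the closed normal subgroup generated by $\rho_1,\dots,\rho_r$, where $\rho_i\in F_{\nu_i}$ and $\nu_i\ge2$. If
$$1-nt+t^{\nu_1}+\cdots+t^{\nu_r}\le0$$
for some $t$ with $0<t<1$, then $G$ is infinite.} \bigskip

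Now let $q$ be odd and $4\le n<q$. Fix $n+1$ distinct points $b_0,b_1,\dots,b_n$ of $\mathbb{P}^1(\mathbb{F}_q)$, and let $\mathsf{U}$ be the set of the remaining $q-n$ rational points. Put $K=\mathbb{F}_q(x)$ and $K'=\overline{\mathbb{F}}_q(x)$. \medskip

By Grothendieck's theorem \cite[Exp. XIII, Cor. 2.12]{sga}, the Galois group of the maximal pro-$2$ extension of $K'$ unramified outside the $b_i$ has generators $\tau_0,\dots,\tau_n$ and the single defining relation $\tau_0\tau_1\cdots\tau_n=1$, where $\tau_i$ generates an inertia group over $b_i$. Let $\Omega$ be the largest subextension in which all ramification indices are at most $2$. Then
\begin{equation}
\Delta=\textrm{Gal}(\Omega/K')\cong F\big/\big\langle\!\big\langle\,\xi_1^2,\dots,\xi_n^2,\ (\xi_1\cdots\xi_n)^2\,\big\rangle\!\big\rangle,
\label{eq:Delta}
\end{equation}
where the brackets denote the closed normal closure. We continue to write $\tau_i$ for the image of $\tau_i$ in $\Delta$; it corresponds to $\xi_i$ for $1\le i\le n$. Let $\Delta_j$ be the image of $F_j$ in $\Delta$. \medskip

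Since the $b_i$ are rational, $\Omega$ is normal over $K$. Setting $\Pi=\textrm{Gal}(\Omega/K)$, we have the exact sequence
$$1\longrightarrow\Delta\longrightarrow\Pi\longrightarrow\textrm{Gal}(\overline{\mathbb{F}}_q/\mathbb{F}_q)=\widehat{\mathbb{Z}}\longrightarrow1,$$
and each $\Delta_j$ is normal in $\Pi$. For every $P\in\mathsf{U}$ choose a place of $\Omega$ over $P$, and let $\varphi_P\in\Pi$ be its Frobenius automorphism. This element topologically generates the decomposition group of the chosen place. Because $P$ has degree one, $\varphi_P$ maps to $1\in\widehat{\mathbb{Z}}$. Hence all the $\varphi_P$ lie in one coset of $\Delta$, and for each $P$ the group $\Pi$ is the semidirect product of $\Delta$ with the closure of $\langle\varphi_P\rangle$. \medskip

Define
$$\kappa_i(P)=\tau_i^{-1}\varphi_P\tau_i\varphi_P^{-1},\qquad 1\le i\le n.$$
There is only one place of $K'$ over $b_i$, so $\Delta$ is transitive on the places of $\Omega$ over $b_i$. The elements $\tau_i$ and $\varphi_P\tau_i\varphi_P^{-1}$ generate inertia groups at two of these places, and these groups have order at most $2$. The two elements are therefore conjugate in $\Delta$. Thus $\kappa_i(P)$ is a commutator in $\Delta$, and
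\begin{equation}
\kappa_i(P)\in\Delta_2.
\label{eq:kappa}
\end{equation}

Given a subset $S\subseteq\mathsf{U}$ and a point $P_0\in S$, let $G_S$ be the quotient of $\Delta$ by the closed normal subgroup generated by the elements
\begin{equation}
\kappa_i(P_0)\quad(1\le i\le n),\qquad\varphi_{P_0}^{-1}\varphi_P\quad(P\in S,\ P\ne P_0).
\label{eq:rel}
\end{equation}

\noindent {\bf Proposition 2.2.} {\it Suppose that $G_S$ is infinite. Then for every $a\ge0$ there is a curve $X_a$ over $\mathbb{F}_q$ and a Galois cover $X_a\to\mathbb{P}^1$ of degree $2^a$, in which every point of $S$ splits completely, and for which
\begin{equation}
g(X_a)-1\le\frac{n-3}{4}\,2^a.
\label{eq:genus}
\end{equation}
Consequently, $A(q)\ge 4|S|/(n-3)$.} \medskip

\noindent {\it Proof.} Let $\pi:\Delta\to G_S$ be the projection. The continuous homomorphisms $\sigma\mapsto\pi(\sigma)$ and $\sigma\mapsto\pi(\varphi_{P_0}\sigma\varphi_{P_0}^{-1})$ agree on the generators $\tau_1,\dots,\tau_n$, so they are equal. It follows that $\pi$ extends to a continuous homomorphism $\Pi\to G_S$ with $\pi(\varphi_{P_0})=1$. By (\ref{eq:rel}) we then have $\pi(\varphi_P)=1$ for all $P\in S$. \medskip

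An infinite pro-$2$ group has a quotient of order $2^a$ for every $a$. Such a quotient of $G_S$ is the Galois group of an extension $K_a/K$ inside $\Omega$, in which all points of $S$ split completely. Since $K_a$ has a place of degree one over $\mathbb{F}_q$, it is the function field of a geometrically irreducible curve $X_a$. The cover is ramified at most over the $n+1$ points $b_i$, with indices at most $2$, and $q$ is odd. The Hurwitz formula gives
$$2g(X_a)-2\le 2^a\left(-2+\frac{n+1}{2}\right),$$
which is (\ref{eq:genus}). Finally, $|X_a(\mathbb{F}_q)|\ge2^a|S|$. Hence $g(X_a)\to\infty$, by Weil's bound, and the estimate for $A(q)$ follows. $\square$

\section{Choosing the split points.}

Let $k\ge1$ and $N\ge1$ be integers, and let $T$ be any subset of $\mathsf{U}$ for which
\begin{equation}
|T|\ge 2^{B_k(n)}N.
\label{eq:T}
\end{equation}
The elements $\varphi_P$, for $P\in T$, lie in a single coset of $\Delta$. By (\ref{eq:B}), this coset is a union of at most $2^{B_k(n)}$ cosets of $\Delta_{k+1}$. Hence there is a subset $S\subseteq T$ with $|S|=N$ for which
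$$\varphi_{P_0}^{-1}\varphi_P\in\Delta_{k+1},\qquad\textrm{for all }P_0,P\in S.$$
Note that no information about the distribution of the Frobenius elements is used in this step. \medskip

Fix $P_0\in S$ and lift the elements (\ref{eq:rel}) to $F$. By (\ref{eq:Delta}) and (\ref{eq:kappa}), the group $G_S$ is defined as a quotient of $F$ by $(n+1)+n$ relations in $F_2$ and $N-1$ relations in $F_{k+1}$. Theorem 2.1 shows that $G_S$ is infinite whenever
$$1-nt+(2n+1)t^2+Nt^{k+1}\le0$$
for some $t\in(0,1)$. Putting $t=1/u$, we have proved the following. \bigskip

\noindent {\bf Theorem 3.1.} {\it Suppose that $T\subseteq\mathsf{U}$ satisfies (\ref{eq:T}), and that
\begin{equation}
N\le u^{k-1}\big(u(n-u)-2n-1\big)
\label{eq:N}
\end{equation}
for some real $u>1$. Then $T$ contains a set $S$ of $N$ points for which $G_S$ is infinite.} \bigskip

We now choose the parameters. Fix $k\ge1$ and $0<\eta<1$, write $L=\log_2q$, and set
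\begin{equation}
n=\left\lfloor\big(k(1-\eta)L\big)^{1/k}\right\rfloor,\qquad u=\frac{kn}{k+1}.
\label{eq:par}
\end{equation}
Let $N$ be the integer part of the right side of (\ref{eq:N}). As $q\to\infty$ we have $n\to\infty$ and
$$N\sim\frac{k^k}{(k+1)^{k+1}}\,n^{k+1},\qquad B_k(n)\sim(1-\eta)L.$$
Since $N$ is bounded by a power of $L$, this gives
\begin{equation}
2^{B_k(n)}N=q^{1-\eta+o(1)},\qquad\frac{4N}{n}\sim4(1-\eta)\left(\frac{k}{k+1}\right)^{k+1}L.
\label{eq:asy}
\end{equation}
The first relation shows that $T=\mathsf{U}$ satisfies (\ref{eq:T}) for large $q$. Theorem 3.1 and Proposition 2.2 now yield
$$\liminf_{q\to\infty}\frac{A(q)}{\log_2q}\ge4(1-\eta)\left(\frac{k}{k+1}\right)^{k+1}.$$
Letting $\eta\to0$ and $k\to\infty$ gives the first assertion of Theorem 1.2. \bigskip

\noindent {\bf Corollary 3.2.} {\it For odd $q\to\infty$ we have $A(q)\ge(4/e-o(1))\log_2q$.}

\section{Cubic relations and an explicit bound.}

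When $k=2$ the number of boxes can be reduced, because the Frobenius elements need only agree modulo the quadratic relations which are imposed in any case. \bigskip

\noindent {\bf Proposition 4.1.} {\it Let $q$ be odd, and let $n\ge4$ and $N\ge1$ be integers satisfying
$$N\le\frac{4n^3}{27}-\frac{4n^2}{3}-\frac{5n}{3},\qquad q-n\ge2^{n(n-1)/2-1}N.$$
Then $A(q)\ge4N/(n-3)$.} \medskip

\noindent {\it Proof.} Put $\beta=c_2-(2n+1)=n(n-3)/2-1\ge0$, so that $|\mathsf{U}|\ge2^{n+\beta}N$. Since $[\Delta:\Delta_2]\le2^n$, there is a set $T\subseteq\mathsf{U}$ of at least $2^\beta N$ points whose Frobenius elements lie in one coset of $\Delta_2$. Fix $P_1\in T$. \medskip

Consider the $n+1$ relations in (\ref{eq:Delta}), together with lifts to $F_2$ of the $n$ elements $\kappa_i(P_1)$. Choose a subspace of $F_2/F_3$ of dimension exactly $2n+1$ which contains their images. Let $V$ be its inverse image in $F_2$, and let $\overline V$ be the image of $V$ in $\Delta$. Then
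$$\Delta_3\subseteq\overline V\subseteq\Delta_2,\qquad[\Delta_2:\overline V]\le2^\beta.$$
The elements $\varphi_{P_1}^{-1}\varphi_P$, for $P\in T$, lie in $\Delta_2$. Hence there is a set $S\subseteq T$ of $N$ points for which they lie in one coset of $\overline V$. Fix $P_0\in S$. Then $\varphi_{P_0}^{-1}\varphi_P\in\overline V$ for all $P\in S$. \medskip

Write $\varphi_{P_0}=\varphi_{P_1}\sigma$, with $\sigma\in\Delta_2$. Since $\sigma\tau_i\sigma^{-1}\equiv\tau_i$ (mod $\Delta_3$) and $\Delta_3$ is normal in $\Pi$, we have $\kappa_i(P_0)\equiv\kappa_i(P_1)$ (mod $\Delta_3$). Thus $\kappa_i(P_0)\in\overline V$, as well. This shows that $G_S$ is defined as a quotient of $F$ by
$$(n+1)+n+(N-1)=2n+N$$
relations, all of which can be chosen in $V$. \medskip

Now choose $v_1,\dots,v_{2n+1}\in V$ whose images form a basis of $V/F_3$, taking $v_i=\xi_i^2$ for $1\le i\le n$. Each of the other $n+N$ relations of $G_S$ can be multiplied by a product of the $v_i$ so as to lie in $F_3$. Let $G$ be the quotient of $F$ defined by the $v_i$ and these $n+N$ modified relations. Then $G$ is a quotient of $G_S$. For $t=3/(2n)$ we have
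$$1-nt+(2n+1)t^2+(n+N)t^3=t^3\left(N-\frac{4n^3}{27}+\frac{4n^2}{3}+\frac{5n}{3}\right)\le0.$$
By Theorem 2.1, $G$ is infinite. Hence $G_S$ is infinite, and Proposition 2.2 applies. $\square$ \bigskip

The next theorem completes the proof of Theorem 1.2. \bigskip

\noindent {\bf Theorem 4.2.} {\it If $q>2^{1341}$ is odd, then $A(q)>\log_2q+6$.} \medskip

\noindent {\it Proof.} Set
$$N_n=\left\lfloor\frac{4n^3}{27}-\frac{4n^2}{3}-\frac{5n}{3}\right\rfloor,\qquad Q_n=n^3\,2^{n(n-1)/2-3},$$
and let $n$ be the largest integer with $Q_n\le q$. Since $Q_{52}=140608\cdot2^{1323}<2^{1341}$, we have $n\ge52$. Furthermore,
$$2^{n(n-1)/2-1}N_n\le\frac{16}{27}Q_n\le q-n.$$
Proposition 4.1 therefore gives
\begin{align*}
A(q)\ge\frac{4N_n}{n-3}&>\frac{1}{n-3}\left(\frac{16n^3}{27}-\frac{16n^2}{3}-\frac{20n}{3}-4\right)\\
&=\frac{16n^2}{27}-\frac{32n}{9}-\frac{52}{3}-\frac{56}{n-3}\\
&>\frac{16n^2}{27}-\frac{32n}{9}-19.
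\end{align*}
On the other hand, $q<Q_{n+1}$ means that
$$\log_2q<\frac{n(n+1)}{2}-3+3\log_2(n+1).$$
Subtracting, we find that
$$A(q)-\log_2q>\frac{5n^2}{54}-\frac{73n}{18}-16-3\log_2(n+1).$$
The right side is increasing for $n\ge52$, and its value at $n=52$ is $6.29\ldots$. $\square$ \bigskip

\noindent {\bf Example 1.} For the Mersenne prime $p=2^{2203}-1$ take $n=66$ and $N=36674$. Then $2^{2144}N<2^{2160}$, so Proposition 4.1 gives
$$A(p)\ge\frac{146696}{63}>2328.$$
The threshold (\ref{eq:thr}) is less than $2204$, while $\frac1{96}\log_2p<23$. \bigskip

\noindent {\bf Example 2.} Some smaller primes are also covered. With $n=42$ and $N=8554$ we obtain $A(p)\ge34216/39>877.3$, for all $p>2^{874}$. Thus (\ref{eq:thr}) holds for every prime between $2^{874}$ and $2^{877}$.

\section{The codes.}

We recall Goppa's construction (see \cite[\S 2.2]{st}). Let $X$ be a curve of genus $g$ over $\mathbb{F}_q$ with $m$ distinct rational points, and let $1\le d\le m$. Choose a divisor $D$ of degree $m-d$ whose support avoids these points. This is possible by the approximation theorem, applied to a multiple of one rational point. Evaluate the functions in the Riemann--Roch space $\mathcal{L}(D)$ at the $m$ points. A nonzero function in $\mathcal{L}(D)$ vanishes at no more than $m-d$ of them. The resulting linear code $C$ therefore has minimum distance at least $d$, and
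\begin{equation}
\dim(C)\ge m-d+1-g.
\label{eq:goppa}
\end{equation}
Applying this to a sequence of curves with $|X(\mathbb{F}_q)|/g\to A(q)$ gives the bound of \cite{tvz}:
\begin{equation}
\alpha_q^{\rm lin}(\delta)\ge1-\delta-\frac{1}{A(q)}.
\label{eq:tvz}
\end{equation}

\noindent {\it Proof of Theorem 1.1.} By (\ref{eq:tvz}), it is enough to show that
\begin{equation}
H_p(\delta)-\delta>\frac1{A(p)}.
\label{eq:need}
\end{equation}
At $\delta=\frac{p-1}{2p-1}$ the left side equals $\log_p(2-1/p)$. By concavity, $\log_2(1-y)\ge-2y$ for $0\le y\le\frac12$. Hence $\log_2(2-1/p)\ge1-1/p$, and
$$\frac{1}{\log_p(2-1/p)}\le\log_2p+\frac{\log_2p}{p-1}<\log_2p+1<A(p),$$
by Theorem 4.2. Thus (\ref{eq:need}) holds at $\delta=\frac{p-1}{2p-1}$, and by continuity in a neighborhood of this point. \medskip

For the second assertion, note that
$$H_p(\delta)-\delta=\frac{H_2(\delta)+\delta\log_2(1-1/p)}{\log_2p}\ge\frac{H_2(\delta)-2/p}{\log_2p}.$$
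On $[0.18,\,0.82]$ we have $H_2(\delta)\ge H_2(0.18)>0.68$. By Corollary 3.2,
$$\frac1{A(p)}\le\frac{e/4+o(1)}{\log_2p},\qquad\frac e4<0.6796.$$
Hence (\ref{eq:need}) holds on the whole interval when $p$ is large. $\square$

\section{All lengths and all genera.}

\subsection{Filling the gaps between powers of $2$.}

The degrees of the covers in Proposition 2.2 are powers of $2$. To obtain intermediate degrees we use the freedom to choose the set $T$ in Theorem 3.1. \bigskip

\noindent {\bf Proposition 6.1.} {\it Let $\gamma>e/4$, and let $q$ be odd and sufficiently large in terms of $\gamma$. Then for every sufficiently large $m$ there is a curve $Y$ over $\mathbb{F}_q$ with}
$$|Y(\mathbb{F}_q)|\ge m,\qquad g(Y)\le\frac{\gamma m}{\log_2q}.$$

\noindent {\it Proof.} Choose $k\ge1$ and $0<\eta<1$ so that
\begin{equation}
\frac{1+\eta}{4(1-\eta)}\left(\frac{k+1}{k}\right)^{k+1}<\gamma,
\label{eq:gamma}
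\end{equation}
and take $n$ and $N$ as in (\ref{eq:par}) and the line following it. Fix an even integer $R\ge2/\eta$, and let $r$ be an odd integer with $R<r<2R$. \medskip

There are $\binom qr$ monic polynomials of degree $r$ having $r$ distinct roots in $\mathbb{F}_q$. At least $\binom qr/q^{r-1}$ of them agree in all coefficients except the constant term. Hence, for large $q$, there is a polynomial $f$ of degree $r$ such that $f(y)-c$ has $r$ distinct roots in $\mathbb{F}_q$ for at least $q/(2\,r!)$ values $c\in\mathbb{F}_q$. Let $T$ be the set of these values which lie in $\mathsf{U}$. By (\ref{eq:asy}), this set satisfies (\ref{eq:T}) when $q$ is large. Theorem 3.1 and Proposition 2.2 provide a set $S\subseteq T$ of $N$ points and curves $X_a$ in which these points split. \medskip

Let $Y_{r,a}$ be the curve whose function field is the compositum of $\mathbb{F}_q(X_a)$ and $\mathbb{F}_q(y)$, where $f(y)=x$. Both fields are separable over $K$, and their degrees are relatively prime, so the compositum has degree $2^ar$. The points of $S$ split completely in both fields, and therefore in the compositum. Thus $Y_{r,a}$ is geometrically irreducible and
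$$|Y_{r,a}(\mathbb{F}_q)|\ge2^arN.$$
Castelnuovo's inequality \cite[Thm. 3.11.3]{st} states that a compositum of two function fields of genera $g_1,g_2$, having degrees $n_1,n_2$ over them, has genus at most $n_1g_1+n_2g_2+(n_1-1)(n_2-1)$. With (\ref{eq:genus}) this gives
$$g(Y_{r,a})\le r\,g(X_a)+(r-1)(2^a-1)\le\frac{n+1}{4}\,2^ar.$$

For each $a$, the successive ratios in the sequence
$$2^a(R+1),\ 2^a(R+3),\ \dots,\ 2^a(2R-1),\ 2^{a+1}(R+1)$$
are at most $1+2/R\le1+\eta$. Hence for every large $m$ we can choose $r$ and $a$ with $m\le2^arN\le(1+\eta)m$. For this choice,
$$g(Y_{r,a})\le(1+\eta)\frac{n+1}{4N}\,m\le\frac{\gamma m}{\log_2q},$$
by (\ref{eq:asy}) and (\ref{eq:gamma}). $\square$ \bigskip

Theorem 1.3(a) follows from (\ref{eq:goppa}), on taking $\gamma=e/4+\varepsilon$.

\subsection{Prescribing the genus.}

To reach a given genus we pass to a double cover, following \cite{ehk}. Another use of the box principle makes all the chosen points split in this cover. \bigskip

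\noindent {\it Proof of Theorem 1.3(b).} Fix $\gamma>e/4$ and $0<\theta<1$. Let $q$ be so large that Proposition 6.1 applies and
$$(1-\theta)\left(1+\frac{2\gamma}{L}\right)\le1-\frac\theta2,\qquad L=\log_2q.$$
Given a large integer $g$, put
$$m=\left\lfloor\frac{(1-\theta)gL}{2\gamma+1}\right\rfloor.$$
Choose a curve $Y$ of genus $g_0\le\gamma m/L$, with a set $\Sigma$ of $m$ rational points, and put $s=g+1-2g_0$. Then $s\ge g/(2\gamma+1)$, so that $m\le(1-\theta)sL$ and
\begin{equation}
m+2g_0\le\left(1-\frac\theta2\right)sL.
\label{eq:s}
\end{equation}

Let $\mathcal{C}$ be the group of divisors of $Y$ prime to $\Sigma$, modulo the divisors of functions taking the value $1$ at every point of $\Sigma$. There is an exact sequence
$$(\mathbb{F}_q^\times)^m\longrightarrow\mathcal{C}\longrightarrow\textrm{Pic}(Y)\longrightarrow0.$$
Here $\textrm{Pic}(Y)\cong\mathbb{Z}\oplus\textrm{Pic}^0(Y)$, and the finite group $\textrm{Pic}^0(Y)$ has $2$-rank at most $2g_0$. It follows that $|\mathcal{C}/2\mathcal{C}|\le2^{m+2g_0+1}$. \medskip

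The number of places of degree $s$ on $Y$ is at least $\big(q^s-(2+7g_0)q^{s/2}\big)/s$, by \cite[Cor. 5.2.10]{st}. In view of (\ref{eq:s}), this exceeds $|\mathcal{C}/2\mathcal{C}|$ when $g$ is large. Hence there are distinct places $P,P'$ of degree $s>1$, a divisor $E$, and a function $z$ with
$$\textrm{div}(z)=P-P'+2E,\qquad z=1\ \textrm{on}\ \Sigma.$$
The double cover of $Y$ obtained by adjoining $\sqrt z$ is ramified exactly at $P$ and $P'$, and every point of $\Sigma$ splits in it. Its genus is $2g_0-1+s=g$. Therefore $N_q(g)\ge2m$, and
$$\liminf_{g\to\infty}\frac{N_q(g)}{g}\ge\frac{2(1-\theta)}{2\gamma+1}\log_2q.$$
The coefficient tends to $4/(e+2)$ as $\theta\to0$ and $\gamma\to e/4$. This proves the theorem. $\square$

\end{document}
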